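\documentclass{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{maincor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\age}{\operatorname{age}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Imm}{\operatorname{Im}}

\begin{document}

\title{Pencils of abelian varieties and rational connectedness}
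\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a rationally connected complex variety carrying a pencil of abelian
varieties has dimension at most $13$, and that this bound is attained. More generally,
in every dimension, the members of a pencil of varieties of Kodaira dimension $0$ on a
rationally connected variety have irregularity at most $12$. The proof uses the behaviour
of N\'eron models under base change, a lower bound for the height coming from theta
constants, and the Reid--Tai criterion.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth projective variety over $\C$, let $f\colon X\dashrightarrow\proj^1$ be a
pencil with irreducible general member, and let $F$ be a smooth projective model of this
member. Following \cite{CP}, $f$ is called a \emph{Halphen pencil} if $F$ has Kodaira
dimension $0$. We say that $f$ is a \emph{pencil of abelian varieties} if $F$ is birational to
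an abelian variety. On the plane the two notions agree, and their classification is
classical \cite{Dol}. This paper answers the following question:
\emph{in which dimensions does there exist a rationally connected variety with a pencil of
abelian varieties?}

The standard examples are quotients. Let $E$ be the elliptic curve with an automorphism of order $6$.
The varieties $E^g/\mu_6$ are rationally connected exactly for $g\le 5$. Quotients of this kind go back to Ueno \cite{Ueno} and were studied
by Campana \cite{Cam} and by Koll\'ar and Larsen \cite{KL}. Therefore $(E^g\times\proj^1)/\mu_6$
is an example of dimension $g+1\le 6$. Koll\'ar and Larsen determined the possible eigenvalues
of the automorphisms which make a quotient of an abelian variety uniruled. Their results
do not bound the dimension, since every projective space is such a quotient, and they do not
concern families with varying moduli.

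For such families one has the canonical bundle formula of Kodaira, which Ueno extended to abelian
surfaces \cite{Ueno2}. It does not give a bound directly, because neither the degree of the moduli part
nor the contribution of a singular fibre needs to grow with the dimension of the fibres. We are
not aware of any previous upper bound, even for $X=\proj^n$.

\begin{maintheorem}
Let $X$ be a rationally connected smooth projective variety over $\C$, and let $f$ and $F$ be as
above. If the Albanese map of $F$ is surjective, then $h^0(F,\Omega^1_F)\le 12$. In particular,
if $f$ is a pencil of abelian varieties, then
\[ \dim X\le 13. \]
Conversely, for every $2\le n\le 13$ there exists a rationally connected variety of dimension
$n$ with a pencil of abelian varieties.
\end{maintheorem}

Some assumption on $F$ is needed, as pencils of plane curves show. By a theorem of Kawamata
\cite{Kaw}, the Albanese map of a variety of Kodaira dimension $0$ is surjective. This gives
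the first part of the next statement.

\begin{maincor}
The general member of a Halphen pencil on a rationally connected variety has irregularity at
most $12$. For $n\ge 14$ there is no pencil of abelian varieties on $\proj^n$, nor on any Fano
manifold of dimension $n$.
\end{maincor}

Both results are statements about an abelian variety $A$ over $\C(t)$ whose total space is
rationally connected. The proof rests on two ideas:
\begin{enumerate}
\item the vanishing of the plurigenera singles out an orbifold structure on $\proj^1$. On a
suitable rational cover, $A$ becomes constant up to a factor of bounded dimension;
\item a large constant factor requires a cover of large degree. This forces the height of $A$ to be so small
that $A$ can have no bad fibre away from the branch points.
\end{enumerate}

The example of dimension $13$ is the quotient of $C\times\proj^1$ by a cyclic group of order
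$840$, where $C$ is an abelian variety of dimension $12$. We do not know whether it is rational, so we
do not claim that the bound is optimal for projective spaces. Our argument uses in an essential way that the base
of the fibration is a curve.

\subsection*{Content of the paper}
Section~\ref{sec.age} collects elementary estimates for the age of an automorphism. In
Section~\ref{sec.quot} we bound the dimension of the rationally connected quotients of abelian
varieties by finite subgroups of $\operatorname{PGL}_2(\C)$, and we construct the examples.
Section~\ref{sec.neron} reviews the Hodge bundle of the N\'eron model, and
Section~\ref{sec.height} gives the lower bound for the height. In Section~\ref{sec.pluri} we
construct pluricanonical forms on the total space. These ingredients are combined in
Section~\ref{sec.proof}.

\subsection*{Notation}
We work over $\C$ and write $K=\C(\proj^1)$. The fractional part of $x\in\R$ is $\{x\}$, and
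$\varphi$ is Euler's function. A singular variety is called rationally connected if its
resolutions are. A \emph{total space} of an abelian variety $A$ over $K$ is a smooth projective
variety with a morphism to $\proj^1$ whose generic fibre is $A$. Finite groups act on abelian
varieties by automorphisms fixing the origin.

We shall use the theorem of Graber, Harris and Starr \cite{GHS} in two forms. A fibration with
rationally connected base and rationally connected general fibre has rationally connected total space. The base of
the maximal rationally connected fibration is not uniruled.

\section{Review of the age of an automorphism}\label{sec.age}

Let $h$ be an automorphism of finite order of a complex vector space $T$, with eigenvalues
$e^{2\pi i\alpha_j}$, $0\le\alpha_j<1$. Its \emph{age} is $\age(h)=\sum_j\alpha_j$.

\begin{definition}
We say that $h$ is \emph{balanced} if its characteristic polynomial on $T\oplus\overline T$ has
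rational coefficients.
\end{definition}

Powers of a balanced automorphism are balanced. An automorphism of finite order of a
semi-abelian variety is balanced on the Lie algebra. For a torus this follows from the action on
the cocharacters, and for an abelian variety from the action on $H_1$.

Let $h$ be balanced, and let $T_d$ be the sum of the eigenspaces whose eigenvalues have order
$d$. For $d\ge3$ we can write $T_d$ as a direct sum of $h$-stable subspaces of dimension
$\varphi(d)/2$, each containing exactly one eigenvalue from every conjugate pair of primitive $d$-th
roots of unity. We call them \emph{blocks of order $d$}. A block of order $2$ is a line in $T_2$.
On a block $B$ of order $d$ the automorphism $h$ is balanced and has age at least $m(d)\dim B$,
where $m(2)=1/2$ and
\[ m(d)=\frac{2}{\varphi(d)}\sum_{0<j<d/2,\ (j,d)=1}\frac jd\qquad (d\ge 3). \]
We shall need the following values.
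\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccccccccc}
d&2&3&5&6&7&9&10&14&15&18&30\\ \hline
m(d)&\frac12&\frac13&\frac3{10}&\frac16&\frac27&\frac7{27}&\frac15&\frac3{14}&\frac7{30}
&\frac{13}{54}&\frac4{15}
\end{array}
\]
Estimates of the next kind go back to Tai \cite{Tai}; see also \cite{KL}.

\begin{lemma}\label{lem.age}
We have $m(d)=1/4$ if $4\mid d$, and $m(d)\ge1/5$ for every $d\ne6$. Hence, if $h$ is balanced
and has $r$ eigenvalues different from $1$, counted with multiplicity, then:
\begin{enumerate}
\item $\age(h)\ge r/6$, and equality implies that all of them have order $6$;
\item $\age(h)\ge r/5$ if none of them has order $6$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $d\ge3$, $m(d)$ is the mean distance of $j/d$ from $\Z$, for $j\in(\Z/d)^*$. The sum of the
distances of $j/e$ from $\Z$ over all $j\in\Z/e$ is $e/4$ for $e$ even and $e/4-1/(4e)$ for $e$
odd. By M\"obius inversion, $m(d)=1/4$ if $4\mid d$. Otherwise, if $d_0$ is the odd part of $d$,
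\[ \left|m(d)-\frac14\right|=\frac{1}{4d_0\,\varphi(d)}\prod_{p\mid d_0}(p-1)\le\frac1{4d_0}. \]
This gives $m(d)\ge1/5$ for $d_0\ge5$. The cases $d=2,3,6$ are in the table.
\end{proof}

\section{Rationally connected quotients of abelian varieties}\label{sec.quot}

Let $G$ be a finite group and let $T$ be a complex representation on which every element is
balanced. A \emph{rational component} of $T$ is the sum of the isotypic components belonging to
one Galois orbit of irreducible characters. For a cyclic group, these are the spaces $T_d$ of a
generator.

\begin{definition}
We say that $T$ is \emph{small} if, for every nonzero sum $T'$ of rational components, there is
$h\in G$ with $0<\age(h|_{T'})<1$. We denote by $D(n)$ the supremum of the dimensions of the small
representations of $\Z/n$.
\end{definition}

A sum of rational components of a small representation is small. A small representation has no
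nonzero invariant vector. The next two lemmas are essentially contained in \cite{KL}.

\begin{lemma}\label{lem.small}
Let $G$ act on an abelian variety $C$. If $C/G$ is rationally connected, then $\Lie C$ is small.
\end{lemma}

\begin{proof}
A nonzero sum $T'$ of rational components is isomorphic to the Lie algebra of a $G$-equivariant
quotient $C'$ of $C$, and $C'/G$ is rationally connected. Suppose that every element acting
nontrivially on $T'$ has age at least $1$. Then $C'\to C'/G$ is \'etale in codimension one, and
$C'/G$ has canonical singularities by the Reid--Tai criterion \cite{Reid,Tai}. Its canonical class is
torsion, so its Kodaira dimension is $0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem.rc}
Let $h$ be an automorphism of finite order of an abelian variety $C$. If $\age(h)<1$ on $\Lie C$
and $1$ is not an eigenvalue, then $C/\langle h\rangle$ is rationally connected.
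\end{lemma}

\begin{proof}
Choose linear coordinates $z_j$ at the origin which diagonalize $h$. The exponents of $h$ form a
vector $\alpha$ with positive entries. Let $\beta$ be the primitive vector of the lattice
$\Z^{\dim C}+\Z\alpha$ on the ray of $\alpha$. It is the vector of exponents of a power of $h$, and
$\sum\beta_j<1$. Let $Y\to C/\langle h\rangle$ be a resolution containing the toric divisor $E$
defined by $\beta$.

Suppose that $Y$ is not rationally connected. The base of its maximal rationally connected
fibration has dimension $p\ge1$ and is not uniruled, so its canonical class is pseudoeffective
\cite{BDPP}. Hence $\Omega^p_Y$ has a pseudoeffective invertible subsheaf $L$. Outside a subset of
codimension two in $C$ we can pull back $L$, and we obtain a pseudoeffective invertible subsheaf
of the trivial bundle $\Omega^p_C$. Such a subsheaf is generated by a constant form $\theta$,
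which must be an eigenvector of $h$. If $n$ is the order of $h$, then $\theta^{\otimes n}$ is a
rational section of $L^{\otimes n}$ whose divisor is exceptional over $C/\langle h\rangle$. A
pseudoeffective exceptional divisor is effective, so $\theta^{\otimes n}$ is regular on $Y$.

Write $\theta=\sum c_I\,dz_I$. The numbers $\sum_{j\in I}\beta_j$ with $c_I\ne0$ lie in $(0,1)$ and
are congruent modulo $\Z$, so they have a common value $w$. If $\rho$ is an equation of $E$ at
a general point, then $\rho^{-w}\theta$ is a logarithmic form along $E$. Its residue is nonzero,
because the contraction of $\theta$ with $\sum\beta_jz_j\partial/\partial z_j$ is nonzero. Thus
$\theta^{\otimes n}$ has a pole of order $n(1-w)>0$ along $E$, a contradiction.
\end{proof}

\begin{example}\label{ex.sharp}
Let $E$ and $E'$ be the elliptic curves with automorphisms of order $6$ and $4$. For $p=5,7$, let $J_p$
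be the Jacobian of the curve $y^2=x^p+1$. Let $\tau$ act on
\[ C=E^5\times (E')^2\times J_5\times J_7 \]
by $e^{2\pi i/6}$ on the first factor, by $(z_1,z_2)\mapsto(z_2,-iz_1)$ on the second, and through
$x\mapsto e^{2\pi i/p}x$ on $J_p$. Then $\dim C=12$ and $G=\langle\tau\rangle$ has order $840$.

For each of the four factors, some power of $\tau$ is trivial on the preceding factors and
satisfies the hypothesis of Lemma~\ref{lem.rc} on that factor. On $E^5$ we take $\tau$, of age $5/6$. On
$(E')^2$ we take $\tau^6=i$, of age $1/2$. On $J_5$ and $J_7$ we take powers acting as the given automorphisms, of
ages $3/5$ and $6/7$. Forgetting the factors one at a time, starting from the last, exhibits $C/G$ as
a tower of fibrations with rationally connected general fibres. Hence $C/G$ is rationally connected.

Let $G$ act faithfully on $\proj^1$ and put $X=(C\times\proj^1)/G$. The general fibre of
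$X\to C/G$ is $\proj^1$, so $X$ is rationally connected. The general fibre of
$X\to\proj^1/G\simeq\proj^1$ is $C$.

We may replace $E^5$ by $E^j$ with $1\le j\le5$, replace $(E')^2$ by $E'$ with $\tau=i$, and omit any
of the last three factors. In this way every fibre dimension between $1$ and $12$ occurs.
\end{example}

\begin{theorem}\label{thm.cyclic}
We have $D(n)\le12$ for every $n$. Moreover
\[ D(1)=0,\quad D(2)=1,\quad D(3)=2,\quad D(4)=3,\quad D(5)=2,\quad D(12)\le 6, \]
and $D(n)\le5$ for every $n\le23$ with $n\ne12$.
\end{theorem}

\begin{proof}
Let $T$ be a small representation of $\langle\tau\rangle=\Z/n$. Choose an element with age in
$(0,1)$, split off the sum of the rational components on which it is nontrivial, and repeat on its
fixed space. Numbering in reverse order, we get $T=B_1\oplus\cdots\oplus B_s$ and positive integers $e_j$
such that $\tau^{e_j}$ is trivial on $B_1,\dots,B_{j-1}$, while on $B_j$ it has age less than $1$ and no
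nonzero fixed vector. We call the $B_j$ the \emph{steps}. By Lemma~\ref{lem.age}, $\dim B_j\le5$.

Decompose $B_j$ into blocks for $\tau$. A block of order $d$ has \emph{type} $(d,d')$, where
$d'=d/(d,e_j)>1$ is the order of $\tau^{e_j}$ on it. By the age of a block we mean the age of
$\tau^{e_j}$ on it. This is at least $m(d')$ times its dimension, and the ages of the blocks of a step add
up to less than $1$. A block of dimension $5$ would have $d\in\{11,22\}$ and $d'=6$, which is absurd. The
remaining possibilities are
\[
\begin{array}{c|l|l}
\text{dimension}&d&\text{restriction on }d'\\ \hline
1&2,3,4,6&\\
2&5,8,10,12&d'\ne2\\
3&7,9,14,18&d'\ne2,3\\
4&15,20,24,30&d'\in\{6,10,15\}.
\end{array}
\]

We say that $B_j$ \emph{uses} a prime $p$ if $p\mid d'$ for one of its blocks. The order of every block
of $B_j$ divides all the later exponents $e_{j+1},\dots,e_s$. From the table we deduce:
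\begin{itemize}
\item Each of the primes $5$ and $7$ is used by at most one step.
\item If $3\mid e_j$, a block of $B_j$ with $3\mid d'$ has type $(18,6)$. In this case $e_j$ is odd
and $9\nmid e_j$.
\item If $2\mid e_j$, a block of $B_j$ with $2\mid d'$ has type $(4,2)$, $(8,4)$, $(12,6)$,
$(20,10)$ or $(24,6)$. In the first four cases $4\nmid e_j$. In the last case $8\nmid e_j$ and
$3\nmid e_j$.
\end{itemize}

Define the \emph{excess} $x(B_j)$ to be $\dim B_j$, diminished by $2$ if $B_j$ uses $5$ and by $3$ if
$B_j$ uses $7$. To prove $\dim T\le12$ it is enough to show that the total excess is at most $7$.
Call a step \emph{deep} if it has a block with $4\mid d$. We record four facts.

(a) \emph{A step using neither $2$ nor $3$ has excess $0$.} Indeed its blocks have
$d'\in\{5,7\}$ and age greater than $1/2$, so there is only one.

(b) \emph{A step using $3$ but not $2$ is the first one to use $3$. Its excess is at most $3$, and
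at most $2$ if $3$ is used again.} The first assertion follows from the second item above. A block
with $d'=9$ or $d'=15$ must be alone in such a step, and then the excess is $3$ or $2$ respectively. After a
block with $d'=9$ the prime $3$ cannot be used again. In the remaining case, the blocks with $d'=3$ have
total dimension at most $2$, and at most one block has $d'\in\{5,7\}$.

(c) \emph{A step using $2$ but not $3$ has excess at most $3$. The excess is at most $2$ if the step
is not deep, and at most $1$ if moreover it does not use $5$.} By Lemma~\ref{lem.age} the dimension is at
most $4$, so the excess is at most $2$ if $5$ is used and at most $1$ if $7$ is used. Otherwise every $d'$ is
a power of $2$. Then the dimension is at most $3$, and it is $1$ unless the step is deep.

(d) \emph{Let $B_j$ use $2$, and suppose that an earlier step uses $2$. Then $B_j$ is deep. If it
does not use $3$, it is a single block of type $(4,2)$, $(8,4)$ or $(20,10)$, of excess $1$, $2$, $2$.
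If an earlier step is deep, it is a single block of type $(24,6)$, of excess $4$, and $3$ is not used
earlier.} This follows from the third item above. The block is alone in the first case because all the
available blocks have age at least $1/2$. In the second case a block of type $(24,6)$ has age at least
$2/3$, and a block with $d'$ odd has age at least $1/3$.

At most three steps use $2$. We call them $S_1,S_2,S_3$, in order, and we give excess $0$ to those that do not exist.

Suppose first that some step $R$ uses $3$ but not $2$. By (b), the only other step which can use
$3$ is $S_1$, through blocks of type $(18,6)$. By (d), $S_3$ does not exist, $x(S_2)\le2$, and $S_2$ does
not exist if $S_1$ is deep. If $S_1$ does not use $3$, then $x(S_1)+x(S_2)\le4$ by (c), and $x(R)\le3$. If
$S_1$ uses $3$, then $x(R)\le2$. In this case a block of type $(18,6)$ has age at least $1/2$, so the rest of $S_1$ is
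zero, or a line with $d'=4$, or a plane with $d'=10$. Thus $x(S_1)\le4$, with $x(S_1)\le3$ unless $S_1$
is deep, and $x(S_1)+x(S_2)\le5$. In both cases the total excess is at most $7$.

Suppose next that every step using $3$ also uses $2$.
\begin{itemize}
\item If $S_1$ uses $3$, then no later step does, and the total excess is at most $5+2$.
\item If $S_1$ does not use $3$ and is deep, the total is at most $3+4$.
\item If $S_1$ does not use $3$ and is not deep, and $S_3$ does not exist, the total is at most $2+5$.
\item If $S_3$ exists, it has type $(24,6)$. Then $S_1$ is not deep and does not use $3$, and $S_2$ has type $(4,2)$ or
$(20,10)$. In the first case the total is at most $2+1+4$. In the second case $S_1$ does not use $5$, and
the total is at most $1+2+4$.
\end{itemize}
This proves $D(n)\le12$.

For the small values of $n$, let $o_j$ be the order of $\tau^{e_j}$ on $B_j$. The product of the
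$o_j$ divides $n$ and has no prime factor greater than $7$. By Section~\ref{sec.age}, $\dim B_j$ is at most
$1,2,3,2,3$ for $o_j=2,3,4,5,7$ respectively. It is at most $4$ if $6\nmid o_j$, and at most $5$ in any case. For
$n\le23$ these estimates give all the stated upper bounds, except when there are two steps of orders
$4,4$ or of orders $3,6$. In the first case the second step has dimension at most $2$ by (d). In the second
case the step of order $3$ comes first by (b), and the other is a single block of type $(18,6)$. In both cases
$\dim T\le5$. The values for $n=2,3,4$ are attained by the scalar $e^{2\pi i/n}$, and the value for $n=5$ by
$\Lie J_5$.
\end{proof}

\begin{proposition}\label{prop.polyhedral}
A small representation of a noncyclic finite subgroup $G$ of $\operatorname{PGL}_2(\C)$ has
dimension at most $9$.
\end{proposition}

\begin{proof}
Every nontrivial element of $A_4$ has age $1$ on the irreducible representation of dimension
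$3$. Hence a small representation of $A_4$ factors through $\Z/3$ and has dimension at most $2$.

If $G$ is dihedral, $S_4$ or $A_5$, every element is conjugate to its inverse. So the characters are real, and the age of an
element is half the codimension of its fixed space. On every nonzero rational component of a small
representation, some element therefore has a fixed space of codimension $1$. This codimension is the same
for Galois conjugate representations. It follows that the component is irreducible, nontrivial, and has
rational character. The dimensions of all such representations add up to at most
$1+1+1+2+2+2$ for a dihedral group, to $1+2+3+3$ for $S_4$, and to $4+5$ for $A_5$.
\end{proof}

\section{The Hodge bundle of the N\'eron model}\label{sec.neron}

Let $A$ be an abelian variety of dimension $g$ over $K$, with N\'eron model $\sA\to\proj^1$
\cite{BLR}. We write $\omega(A)$ for the dual of the vector bundle $\Lie\sA$, and we use the same notation
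over other curves. If $Y\to\proj^1$ is a finite cover over which $A$ is semistable, the \emph{height}
\[ \lambda=\lambda(A)=\frac{\deg\omega(A_Y)}{\deg(Y/\proj^1)} \]
does not depend on $Y$. It is nonnegative, and it vanishes exactly when $A$ is isotrivial \cite{FC}. In
characteristic $0$ an isogeny induces an isomorphism of the Lie algebras of the N\'eron models, so $\omega(A)$, $\lambda(A)$ and the
automorphisms $\tau_p$ below depend only on the isogeny class.

Let $t$ be a local parameter at $p\in\proj^1$, and let $\sA_k$ be the N\'eron model of $A$ over
$\C[[t^{1/k}]]$. Choose $n$ such that $\sA_n$ is semistable. The module $\Lie\sA_n$ has a basis
$e_1,\dots,e_g$ of eigenvectors for the Galois group $\mu_n$. Let $\alpha_j\in[0,1)\cap\frac1n\Z$ be such
that $t^{\alpha_j}e_j$ is invariant, and put
\[ \tau_p=\operatorname{diag}(e^{2\pi i\alpha_1},\dots,e^{2\pi i\alpha_g}). \]
This is the action of a generator of $\mu_n$ on the Lie algebra of the semi-abelian special fibre, so $\tau_p$ is
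balanced. It is the identity if and only if $A$ is semistable at $p$.

By a theorem of Edixhoven \cite{Edi}, the N\'eron model is the fixed locus of the Galois group in
the Weil restriction of the N\'eron model over a tame Galois extension. Taking $n$ divisible by $k$, we see that
$\Lie\sA_k$ is the module of invariants of $\mu_{n/k}$ in $\Lie\sA_n$. Therefore
\begin{equation}\label{equ.basis}
t^{\{k\alpha_j\}/k}\,e_j\quad(1\le j\le g)\qquad\text{is a basis of }\Lie\sA_k.
\end{equation}
The $\alpha_j$ are Edixhoven's jumps, and $\age(\tau_p)$ is the base change conductor; see \cite{HN}. If
$\pi\colon Y\to\proj^1$ is a finite cover with ramification indices $k_y$, then \eqref{equ.basis} gives
\begin{equation}\label{equ.degree}
\deg\omega(A_Y)=\lambda\deg\pi+\sum_{y\in Y}\age\bigl(\tau_{\pi(y)}^{k_y}\bigr).
\end{equation}

We also recall the analytic description near a point of semistable reduction \cite{FC}. The period
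matrix has the form
\begin{equation}\label{equ.period}
Z(t)=\frac{\log t}{2\pi i}\begin{pmatrix}Q&0\\0&0\end{pmatrix}+Z_0(t),
\end{equation}
where $Z_0$ is holomorphic at $0$ and $Q$ is positive definite, of size equal to the toric rank. For a
principal polarization $Q$ is integral. The coordinate vector fields of $\C^g$ form a basis of
$\Lie\sA$, and $\Imm Z(t)$ is bounded from below by a positive definite matrix.

The \emph{constant part} of $A$ is the largest abelian subvariety of the form $C\times_\C K$, with $C$
an abelian variety over $\C$. The next lemma is a standard form of the semipositivity of Hodge bundles (compare
\cite{Fuj}).

\begin{lemma}\label{lem.ample}
If the constant part of $A$ has dimension $c$, then $\deg\omega(A)\ge g-c$.
\end{lemma}

\begin{proof}
Let $v$ be a global section of $\Lie\sA$. Where $A$ has good reduction, its Hodge norm is
$\|v\|^2=\overline v^{\,T}(\Imm Z)^{-1}v$. With $\xi=(Z-\overline Z)^{-1}v$, a direct computation gives
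\[ \frac{\partial^2\|v\|^2}{\partial t\,\partial\overline t}
   =\|v'-Z'\xi\|^2+\|Z'\overline\xi\|^2. \]
By \eqref{equ.basis} and \eqref{equ.period} the norm is bounded near the remaining points. Being subharmonic,
it is constant, and both terms on the right vanish. This says that $\xi$ is locally constant. Then
$v-Z(\xi+\overline\xi)$ is real and holomorphic, so it is locally constant too. Thus $v$ is a flat
section of the local system with fibres $H_1(A_t,\R)$. By the theorem of the fixed part
\cite[\S4]{Del}, $v$ belongs to $\Lie C$.

Therefore $H^0(\Lie\sA)$ has dimension $c$ and injects into a general fibre. It follows that
$\Lie\sA$ is the direct sum of $\Oh^{\oplus c}$ and of $g-c$ line bundles of negative degree.
\end{proof}

\begin{lemma}\label{lem.constant}
Suppose that a total space of $A$ is rationally connected. Let $Y\to\proj^1$ be a Galois cover with
group $G$, where $Y\simeq\proj^1$, and let $C$ be the constant part of $A_Y$. Then $G$ acts on $C$, the subvariety
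$C\times_\C\C(Y)$ descends to an abelian subvariety $A''\subset A$, and $\Lie C$ is a small representation of $G$.
\end{lemma}

\begin{proof}
The constant part is stable under the Galois action, and its automorphisms are defined over $\C$.
This proves the first two assertions. By Poincar\'e reducibility $A''$ is also a quotient of $A$. Hence a total
space of $A$ dominates $(C\times Y)/G$, and so it dominates $C/G$. Now apply Lemma~\ref{lem.small}.
\end{proof}

\section{A lower bound for the height}\label{sec.height}

We need a lower bound for $\lambda$ which depends neither on the dimension nor on the polarization.
The inequality \eqref{equ.moment} below is a weak form of the formula of de Jong and Shokrieh \cite{dJS}, which expresses
the height in terms of tropical moments. We include a direct proof.

\begin{proposition}\label{prop.height}
If $A$ has bad semistable reduction at some point $p\in\proj^1$, then $\lambda(A)>7/100$.
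\end{proposition}

\begin{proof}
By Zarhin's trick \cite{Zar}, $B=(A\times A^\vee)^4$ has a principal polarization over $K$. We have
$\lambda(B)=8\lambda(A)$, and the toric rank of $B$ at $p$ is $n=8\rho$ with $\rho\ge1$. Let $Q$ be the integral
matrix of \eqref{equ.period} for $B$. For $x\in\R^{8g}$ let $x'\in\R^n$ be the vector of its first $n$ coordinates, and put
\[ q(x)=\min_{\nu\in\Z^n}(x'+\nu)^TQ(x'+\nu). \]

For an even integer $M$, consider the theta constants
\[ \theta[x,y](Z)=\sum_{\nu\in\Z^{8g}}\exp\bigl(\pi i(\nu+x)^TZ(\nu+x)+2\pi i(\nu+x)^Ty\bigr), \]
where $x$ and $y$ run over representatives of $(\frac1M\Z/\Z)^{8g}$. They are modular forms of weight $1/2$, and the
integral symplectic group permutes them up to roots of unity \cite{Igu}. Let $S$ be the set of the characteristics $(x,y)$ for which
$\theta[x,y](Z(t))$ is not identically zero. For $e$ sufficiently divisible,
\[ \Theta=\prod_{(x,y)\in S}\theta[x,y](Z(t))^{2e} \]
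is a nonzero section of $(\det\omega(B))^{\otimes e|S|}$ over the locus of good reduction. By
\eqref{equ.period} it extends holomorphically on a semistable cover. At $p$ we have
$\theta[x,y](Z(t))=O(|t|^{q(x)/2})$. Comparing the degree with the order of vanishing at $p$, we obtain
\[ |S|\,\lambda(B)\ge\sum_{(x,y)\in S}q(x). \]
The characteristics outside $S$ give $M$-torsion points on the theta divisor of a fixed smooth fibre.
This divisor is closed and has measure zero, so their proportion tends to $0$ as $M\to\infty$. Therefore
\begin{equation}\label{equ.moment}
\lambda(B)\ge\int_{\R^{8g}/\Z^{8g}}q(x)\,dx.
\end{equation}

The integral is the mean of the squared $Q$-norm over the Voronoi cell of $\Z^n$. The cell has $Q$-volume
$\sqrt{\det Q}\ge1$, so the mean is at least the corresponding mean over a ball of volume $1$. Hence
\[ 8\lambda(A)\ge\frac n{n+2}\cdot\frac{((4\rho)!)^{1/(4\rho)}}\pi
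   \ge\frac45\cdot\frac{24^{1/4}}\pi>0.56. \qedhere \]
\end{proof}

\section{Pluricanonical forms on the total space}\label{sec.pluri}

For $p\in\proj^1$ define
\[ \gamma_p=\max_{k\ge1}\frac{1-\age(\tau_p^k)}k. \]
The maximum exists and is positive, since $\tau_p$ has finite order. We have $\gamma_p=1$ at the points of
semistable reduction. Put
\[ \delta(A)=\lambda-2+\sum_{p\in\proj^1}(1-\gamma_p). \]
For $g=1$ this is the degree appearing in Kodaira's canonical bundle formula.

\begin{proposition}\label{prop.pluri}
Let $X$ be a total space of $A$. For every sufficiently divisible $n>0$,
\[ h^0(X,nK_X)\ge n\,\delta(A)+1. \]
In particular, if $X$ is rationally connected then $\delta(A)<0$.
\end{proposition}

\begin{proof}
A rational section $\Phi$ of $(\det\omega(A)\otimes\Omega^1_{\proj^1})^{\otimes n}$ defines a rational
$n$-canonical form on $X$, which is regular along the generic fibre. At $p\in\proj^1$, let $\eta$ be the dual of
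$e_1\wedge\cdots\wedge e_g$, in the notation of Section~\ref{sec.neron}. For $n$ divisible enough we can write
\[ \Phi=\phi_p\cdot\Bigl(\eta\wedge\frac{dt}t\Bigr)^{\otimes n},\qquad\phi_p\in\C((t)). \]
The conditions $\ord_t\phi_p\ge n\gamma_p$, for all $p$, define a line bundle of degree $n\delta(A)$ on
$\proj^1$. It is enough to prove that its global sections are regular on $X$.

Let $E$ be a component of multiplicity $k$ of the fibre over $p$. Make the base change $t=s^k$ and normalize.
The resulting variety is \'etale over $X$ above the generic point of $E$, and there it is smooth over the $s$-line. By
the N\'eron mapping property, near these points it maps to $\sA_k$. By \eqref{equ.basis}, the form
$t^{-\age(\tau_p^k)/k}\eta$ generates the sheaf of relative $g$-forms of $\sA_k$. Hence
\[ k\,t^{-\age(\tau_p^k)/k}\,\eta\wedge ds=t^{(1-\age(\tau_p^k))/k}\,\eta\wedge\frac{dt}t \]
is regular at the points above the generic point of $E$. The exponent on the right is at most $\gamma_p$, so $\Phi$ is
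regular along $E$.
\end{proof}

\section{Proof of the main theorem}\label{sec.proof}

The existence statement is Example~\ref{ex.sharp}. For the upper bound, resolve the pencil and let $A$ be the
Albanese variety of its generic fibre. By assumption the generic fibre maps onto a torsor under $A$, and this
torsor has a finite surjective map to $A$ over $K$. So $X$ dominates a total space of $A$, and it remains to prove
the following result.

\begin{theorem}
Let $A$ be an abelian variety of dimension $g$ over $K$. If a total space of $A$ is rationally connected,
then $g\le12$.
\end{theorem}

\begin{proof}
For every $p$ choose an integer $k_p$ which computes $\gamma_p$. Then $\age(\tau_p^{k_p})<1$, and $k_p=1$ at
the semistable points. Proposition~\ref{prop.pluri} gives
\begin{equation}\label{equ.main}
\lambda+\sum_p\frac{\age(\tau_p^{k_p})}{k_p}<2-\sum_p\Bigl(1-\frac1{k_p}\Bigr).
\end{equation}
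In particular the right hand side is positive, and at most three of the $k_p$ exceed $1$.

\smallskip
\emph{Step 1: three points.} Suppose that three of the $k_p$ exceed $1$. Then there is a Galois cover
$Y\to\proj^1$, with $Y\simeq\proj^1$, which has ramification indices $k_p$. Its group $G$ is noncyclic, and the right hand side of
\eqref{equ.main} equals $2/|G|$. By \eqref{equ.degree}, $\deg\omega(A_Y)<2$. By Lemma~\ref{lem.ample} the constant part of
$A_Y$ has codimension at most $1$. By Lemma~\ref{lem.constant} and Proposition~\ref{prop.polyhedral} it has
dimension at most $9$. So $g\le10$.

\smallskip
From now on we assume that $k_p=1$ for $p\ne0,\infty$. We put $k=k_\infty$ and $l=k_0$, and we may assume
$k\le l$. Write
\[ \varepsilon=\lambda+\sum_{p\ne0,\infty}\age(\tau_p). \]
By the cyclic cover of degree $n$ we mean the one branched at $0$ and $\infty$.

\smallskip
\emph{Step 2: the size of $\varepsilon$.} Suppose that $\varepsilon=0$, and take $n$ with
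$\tau_0^n=\tau_\infty^n=1$. By \eqref{equ.degree} and Lemma~\ref{lem.ample}, $A$ becomes constant on the cyclic cover of
degree $n$. Then $g\le D(n)\le12$ by Lemma~\ref{lem.constant} and Theorem~\ref{thm.cyclic}.

So we may assume $\varepsilon>0$. Then $A$ has bad reduction at some point $p\ne0,\infty$. Indeed, otherwise the period map would be a
holomorphic map from $\C$ to a bounded domain, hence constant, and $\varepsilon=\lambda=0$. If $A$ is not semistable at
$p$, then $\age(\tau_p)\ge1/6$. If it is semistable at $p$, Proposition~\ref{prop.height} applies. In both cases
\begin{equation}\label{equ.eps}
\varepsilon>7/100.
\end{equation}

\smallskip
\emph{Step 3: the basic inequalities.} Put
\[ \tau=\tau_0,\qquad N=(k,l),\qquad l=Na,\qquad k=Nb,\qquad u=\age(\tau^l),\qquad
   z=k\varepsilon+\age(\tau_\infty^k). \]
Thus $a\ge b$ are coprime and $u<1$. Multiplying \eqref{equ.main} by $Nab$ gives $az+bu<a+b$. The number $az+bu$ is
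congruent modulo $\Z$ to $Nab\deg\omega(A)$, by \eqref{equ.degree}, so it is an integer. Together with
\eqref{equ.eps} this gives
\begin{equation}\label{equ.z}
\frac{7k}{100}<z\le1+\frac{b-1-bu}a<2,
\end{equation}
and in particular $k\le28$.

Let $C$ be the constant part of $A$ on the cyclic cover of degree $k$. Put $c=\dim C$ and $r=g-c$. By
Lemma~\ref{lem.constant}, $A$ is isogenous to a product $A'\times A''$, where $A''$ is the form of $C$ over $K$. Accordingly $\tau$
acts on a direct sum $T'\oplus T''$ and is balanced on each summand. Here $\dim T'=r$, and $T''\simeq\Lie C$ is a small
representation of $\Z/k$. The fixed space of $\tau^l$ in $T''$ is a small representation of $\Z/N$. Put
\[ w=\max(0,\,c-D(N)), \]
and let $\nu$ be the codimension of the fixed space of $\tau^l$ in $T'$. Then $\tau^l$ has at least $w+\nu$ eigenvalues
different from $1$. By Lemma~\ref{lem.age},
\begin{equation}\label{equ.c}
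c\le D(k),\qquad c\le D(N)+w,\qquad w+\nu\le6u<6.
\end{equation}

On the same cover, \eqref{equ.degree} and Lemma~\ref{lem.ample} give $z+\age(\tau^k)\ge r$. Since $\tau^k$ is trivial
on $T''$, this can be written as
\begin{equation}\label{equ.inverse}
z\ge\age(\tau^{-k}|_{T'})+\dim\ker(\tau^k-1)|_{T'}.
\end{equation}
On the fixed space of $\tau^l$, the order of $\tau^{-k}$ divides $a$. We apply Lemma~\ref{lem.age} separately to this
subspace of $T'$ and to its $\tau$-stable complement, and we obtain
\begin{equation}\label{equ.r}
r\le6z,\qquad\text{and}\qquad r\le5z+\frac\nu6\quad\text{if }6\nmid a.
\end{equation}
Finally, \eqref{equ.z} and \eqref{equ.c} give
\begin{equation}\label{equ.y}
z\le1+y-\frac{b\nu}{6a},\qquad\text{where}\quad y=\frac{b-1-bw/6}a.
\end{equation}

We now assume $g=c+r\ge13$ and derive a contradiction. By \eqref{equ.c}, \eqref{equ.r} and \eqref{equ.y},
\begin{equation}\label{equ.g}
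13\le g\le D(N)+6+w\Bigl(1-\frac ba\Bigr)+\frac{6(b-1)}a<D(N)+12.
\end{equation}
Hence $D(N)\ge2$. Therefore $N\ge3$ and $b\le9$.

\smallskip
\emph{Step 4: the case $k\ge24$.} By \eqref{equ.z} we have $b-1-bu>0.68\,a$. In particular $b>1$, so $a\ge b+1$ and
\[ bu<0.32\,b-1.68. \]
It follows that $6\le b\le9$, that $u<1/6$, and that $7\le a\le11$. Thus $w=\nu=0$, $N\le4$ and $6\nmid a$. Then
$c\le3$ and $r\le5z<10$, so $g\le12$.

Therefore $k\le23$. By Theorem~\ref{thm.cyclic} we have $c\le6$, and $c\le5$ unless $k=12$. So $r\ge7$ and $z\ge7/6$, which
implies $2\le b<a$.

\smallskip
\emph{Step 5: the case $6\nmid a$.} Since $r\ge7$ and $\nu\le5$, \eqref{equ.r} gives $z>6/5$, and so $b/a>1/5$. Then
\eqref{equ.r} and \eqref{equ.y} give
\[ 7\le r\le5+5y+\frac\nu6\Bigl(1-\frac{5b}a\Bigr)\le5+5y. \]
In particular $y\ge2/5$. Moreover $w+5y<w+5(1-w/6)<6$, so $g<D(N)+11$. Hence $D(N)\ge3$, and so $N=4$ or
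$N\ge6$.

If $N\ge6$, then $b\le3$ and $y\le1/2$. So $r=7$, $c=6$ and $k=12$. But then $b=2$ and $y\le1/3$, a contradiction.

If $N=4$, then $b\le5$, and $a\ge7$ when $b=5$. So $y\le3/5$ and $r\le8$. Hence $c\ge5$ and $w\ge2$. But then
$y\le(2b/3-1)/a\le1/3$, again a contradiction.

\smallskip
\emph{Step 6: the case $6\mid a$.} Now $b$ is prime to $6$, so $(N,b)$ is one of $(3,5)$, $(3,7)$, $(4,5)$. In each case
$c\le5$, and so $w\le5-D(N)$. If $N=3$, then \eqref{equ.g} gives $g\le11+(3b-6)/a<13$. If $(N,b)=(4,5)$, it gives
$g\le11+14/a$, and therefore $a=6$.

We are left with $k=20$ and $l=24$, where \eqref{equ.z} reads $z\le(10-5u)/6$. From $r\ge8$ we get $z\ge4/3$ and
$u\le2/5$. The order of $\tau^{24}$ on $T''$ divides $5$, and a block of order $5$ has age at least $3/5$. So $\tau^{24}$ is trivial
on $T''$, and $c\le D(4)=3$. Hence $r\ge10$, which forces
\[ r=10,\qquad z=5/3,\qquad u=0. \]
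Thus $\tau^{24}=1$. By \eqref{equ.inverse} and the equality case of Lemma~\ref{lem.age}, every eigenvalue of $\tau^{-20}=\tau^4$ on $T'$ has order
$6$. So every eigenvalue of $\tau$ on $T'$ has order $24$, and $r$ is a multiple of $\varphi(24)/2=4$. This contradicts
$r=10$ and completes the proof.
\end{proof}

\begin{remark}
Part of the argument applies without rational connectedness. Suppose only that $\delta(A)\le0$, so that
\eqref{equ.main} holds as a weak inequality. If its right hand side vanishes, then $\lambda=0$ and $A$ is isotrivial. Otherwise, in the
situation of Step~1 the constant part of $A_Y$ has codimension at most $2$, and in the situation of Step~3 we have $z\le2$ and
$r\le6z\le12$. Consequently, if the largest isotrivial abelian subvariety of $A$ has codimension at least $13$, then $\delta(A)>0$, and by
Proposition~\ref{prop.pluri} every total space of $A$ has Kodaira dimension $1$.
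\end{remark}

\end{document}
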